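\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
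\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\title{K-stability of smooth intersections of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth complete intersection of $k\ge 2$ quadrics in $\bP^N$ is K-stable when $N\ge 4k$. We also give upper and lower bounds for its stability threshold. For fixed $k$, both exceed $1$ by a quantity of order $N^{-2}$.
\end{abstract}

\maketitle

\section{Introduction}

A Fano manifold carries a K\"ahler--Einstein metric exactly when it is K-polystable \cite{CDS15,Tia15}, and K-polystable Fano varieties are parameterized by projective moduli spaces (see \cite{Xu25}). Since K-stability is an open condition, one well-chosen example settles it for the general member of a family. Deciding it for every smooth member is much harder, especially in high dimension.

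This paper concerns complete intersections. Campo, DeVleming and Duarte Guerreiro \cite[Theorem 1.3]{CDG26} used cyclic covers to prove that the general Fano complete intersection of any multidegree is K-stable, unless it is a projective space or a quadric. The word ``general'' is expected to be unnecessary \cite[Conjectures 1.1 and 1.2]{CDG26}:

\begin{conjecture}\label{conj}
A smooth Fano complete intersection that is neither a projective space nor a quadric is K-stable.
\end{conjecture}

For hypersurfaces, the conjecture is known in Fano index one and two \cite{Fuj19,AZ22}, when the dimension is at least the cube of the index \cite{AZ23}, and for cubics and quartics; see \cite{LX26} for the last two cases and further ranges. In codimension $k\ge2$ and dimension $n$, the results we are aware of cover the following cases:
\begin{itemize}
\item intersections of two quadrics \cite{AGP06};
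\item intersections of three quadrics in $\bP^6$ \cite[Theorem 5.1]{AZ23}, and those in $\bP^7$ whose net contains two quadrics with a common singular point \cite[Theorem 1.9]{CDG26};
\item complete intersections of index one with $n\ge 10k$ \cite{Zhu20}, or of type $(2,n)$ \cite{Hu26}.
\end{itemize}
The proofs for two quadrics rely on simultaneous diagonalization, which is unavailable for three or more.

Our main result removes the generality assumption from \cite[Theorem 1.3]{CDG26} for any number of quadrics, in a range that is linear in that number.

\begin{theorem}\label{thm:main}
Let $k\ge 2$ and $n\ge 3k$. Then every smooth complete intersection $X\subset\bP^{n+k}$ of $k$ quadrics is K-stable.
\end{theorem}

The Fano index of $X$ is $\iota_X=n+1-k$, so the hypothesis says that $\iota_X>\frac23(n+1)$. For instance, every smooth intersection of three quadrics in $\bP^N$ with $N\ge12$ is K-stable. The following consequence is immediate.

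\begin{corollary}
For $k\ge2$ and $n\ge3k$, every smooth complete intersection of $k$ quadrics in $\bP^{n+k}$ admits a K\"ahler--Einstein metric. The isomorphism classes of these varieties are distinct points of the K-moduli space $M^K_{n,v}$, where $v=2^k(n+1-k)^n$.
\end{corollary}

We prove a quantitative form of Theorem \ref{thm:main}, in terms of the stability threshold $\delta(X)$.

\begin{theorem}\label{thm:delta}
For $X$ as in Theorem \ref{thm:main},
\[
1+\frac{(k-1)(n+1-3k)}{(n+1-k)(2n^2-3k+1)}\ \le\ \delta(X)\ \le\ 1+\frac{k(k-1)}{(n+1-k)(n+k)}.
\]
\end{theorem}

The lower bound is proved in two steps. Let $q_1,\dots,q_k\in\bC[y_1,\dots,y_n]$ be the second fundamental form of $X$ at a point, and let $U_m$ be the span of all products of at most $m$ of the polynomials $y_i$ and $q_j$. Give $y_i$ a weight $\alpha_i\in\bN$ and put $|\alpha|=\sum\alpha_i$. The mean weight of $U_m$ is asymptotic to $m\sigma(\alpha)/(n+1)$, for a number $\sigma(\alpha)$ defined precisely in Section \ref{sec:filtrations}. The first step replaces an arbitrary divisor over $X$ by such a weight vector.

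\begin{theorem}[See Theorem \ref{thm:wronskian}]
Let $X$ be as in Theorem \ref{thm:main}, let $H$ be the hyperplane class, and let $E$ be a prime divisor over $X$. There are a point of $X$, coordinates $y_i$ on its tangent space, and $\alpha\in\bN^n$ such that
\[
|\alpha|=A_X(E)\qquad\text{and}\qquad (n+1)\,S(H;E)\le\sigma(\alpha).
\]
\end{theorem}

The proof uses generalized Wronskians, a tool borrowed from Diophantine approximation. Differential operators were recently used in another way to bound $S$-invariants by Cheltsov and Ross \cite{CR26}. The second step is the following estimate.

\begin{theorem}[See Theorem \ref{thm:sigma}]
Let $X$ be as in Theorem \ref{thm:main}. At every point of $X$, in all linear coordinates, and for every $\alpha\in\bN^n$,
\[
\sigma(\alpha)\le\frac{2n^2-3k+1}{2n(n-k)}\,|\alpha|.
\]
\end{theorem}

To prove it, we degenerate the tangent space to the normal cone of the cone of lines $(q_1=\dots=q_k=0)$. This bounds $\sigma(\alpha)-|\alpha|$ by half the vanishing order of a Jacobian. We estimate that order by a Gaussian integral, which plays the role of the singular integral in the circle method \cite{Bir62}. The integral converges because the discriminant of a smooth intersection of quadrics is log canonical.

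We do not prove Conjecture \ref{conj} in full. The convergence of the integral also requires $\iota_X>2k$, and its evaluation uses that the equations are quadratic. Smaller index and higher degrees are not treated here.

\section{Properties of intersections of quadrics}\label{sec:quadrics}

We work over $\bC$, and $\bN$ contains $0$. Throughout the paper, $k\ge2$, $n\ge3k$, and
\[
X=(Q_1=\dots=Q_k=0)\subset\bP^{n+k}
\]
is a smooth complete intersection of quadrics. Thus $-K_X\sim\iota_XH$ with $\iota_X=n+1-k>2k$. We use the same letter for a quadratic form, its symmetric bilinear form and its matrix. For $\lambda\in\bC^k$, put $Q_\lambda=\sum\lambda_jQ_j$. By the Jacobian criterion, the following holds over every field containing $\bC$:
\begin{equation}\label{eq:smooth}
x\ne0,\quad \lambda\neq0,\quad Q_1(x)=\dots=Q_k(x)=0\quad\Longrightarrow\quad Q_\lambda(x,\cdot)\ne0 .
\end{equation}
The \textbf{discriminant} of $X$ is $\Delta(\lambda)=\det Q_\lambda$, a form of degree $n+k+1$. For three quadrics, it is classical that $\Delta$ defines a nodal curve \cite{Bea77}. We need the analogue for all $k$.

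\begin{lemma}\label{lem:lc}
The form $\Delta$ is nonzero, and the pair $(\bC^k\setminus\{0\},(\Delta=0))$ is log canonical.
\end{lemma}

\begin{proof}
Let $F$ be a prime divisor over $\bC^k\setminus\{0\}$, with log discrepancy $A(F)$, valuation ring $(\cO,\fm)$ and residue field $\kappa$. Regard $\lambda$ as an element of $\cO^k$. It is nonzero modulo $\fm$. Choose local coordinates $u_1,\dots,u_k$ at a general point of $F$ with $F=(u_1=0)$. The derivations $D_1=u_1\partial/\partial u_1$ and $D_i=\partial/\partial u_i$ for $i\ge2$ preserve $\cO$ and every power of $\fm$. The determinant of the matrix $(D_i\lambda_j)$ has order $A(F)$. So the exponents $a_1\ge\dots\ge a_k\ge0$ of its Smith normal form add up to $A(F)$. Put $a_j=0$ for $j>k$.

Choose a basis $b_1,b_2,\dots$ of $\cO^{n+k+1}$ that is orthogonal for $Q_\lambda$. Order it so that the numbers $e_j=\ord_FQ_\lambda(b_j)\in\bN\cup\{\infty\}$ are non-increasing. Since $\ord_F\Delta=\sum e_j$, it suffices to show that $e_j\le a_j$ for all $j$.

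Let $e$ be an integer with $0<e\le e_j$, and let $V$ be the $\cO$-span of $b_1,\dots,b_j$. For $b\in V$, the functional $Q_\lambda(b,\cdot)$ takes values in $\fm^e$ on $\cO^{n+k+1}$. Therefore
\[
\sum_l (D_i\lambda_l)\,Q_l(b)=D_i\big(Q_\lambda(b,b)\big)-2Q_\lambda(b,D_ib)\in\fm^e\qquad\text{for all }i.
\]
By the Smith normal form, the reduction of $(Q_1(b),\dots,Q_k(b))$ lies in a subspace of $\kappa^k$ of dimension $\rho=\#\{i:a_i\ge e\}$, and this subspace is independent of $b$. Thus the restrictions of $Q_1,\dots,Q_k$ to $V\otimes\bar\kappa$ span a space of dimension at most $\rho$. The space $V\otimes\bar\kappa$ has dimension $j$ and lies in the kernel of the reduction of $Q_\lambda$. By \eqref{eq:smooth}, the restrictions have no common nonzero zero. Hence $\rho\ge j$, that is, $a_j\ge e$.
\end{proof}

\begin{definition}\label{def:II}
Let $p\in X$. Coordinates $[x_0:y_1:\dots:y_n:z_1:\dots:z_k]$ are \textbf{adapted} to $p$ if $p=[1:0:\dots:0]$ and
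\[
Q_j=x_0z_j+q_j(y)+r_j(y,z),\qquad r_j\in(z_1,\dots,z_k).
\]
The system $q=(q_1,\dots,q_k)$ is the \textbf{second fundamental form} of $X$ at $p$. We write $q_\lambda=\sum\lambda_jq_j$, $I=(q_1,\dots,q_k)\subset\bC[y]$ and $R=\bC[y]/I$.
\end{definition}

Adapted coordinates exist by smoothness, and they stay adapted after a linear change of the $y_i$. The scheme $\Proj R$ parameterizes the lines on $X$ through $p$.

\begin{lemma}\label{lem:normal}
At every point of $X$, the forms $q_1,\dots,q_k$ are a regular sequence, and $R$ is a normal domain of dimension $n-k$.
\end{lemma}

\begin{proof}
If $Q_\lambda$ has corank $j$, then $\Delta$ has multiplicity at least $j$ at $\lambda$. By Lemma \ref{lem:lc}, the locus of such $[\lambda]\in\bP^{k-1}$ has codimension at least $j$. For such $\lambda$, the restriction of $Q_\lambda$ to $(z=0)$ has corank at most $j+k$. Its kernel contains $p$, so $q_\lambda$ has corank at most $j+k-1$. The locus in $\bC^n$ where $dq_1,\dots,dq_k$ are dependent is the union of the kernels of the $q_\lambda$ with $\lambda\neq0$. Its dimension is therefore at most
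\[
(k-1-j)+(j+k-1)=2k-2\le (n-k)-2 .
\]
Every component of $\Spec R$ has dimension at least $n-k$. So $\Spec R$ is a complete intersection that is regular in codimension one. It is thus normal, and it is connected because it is a cone.
\end{proof}

The last two lemmas of this section produce nonzero minors of $q_\lambda$. For a matrix $M$, let $\|M\|$ be the largest absolute value of a minor of $M$. The empty minor $1$ is included, so $\|M\|\ge1$.

\begin{lemma}\label{lem:minors}
In adapted coordinates, there is a constant $C$ such that $|\Delta(\lambda)|\le C|\lambda|^{2k}\|q_\lambda\|$ whenever $|\lambda|\ge1$.
\end{lemma}

\begin{proof}
Expand $\det Q_\lambda$ along the $k$ rows and the $k$ columns indexed by $z$. Each term is a product of at most $2k$ entries and one minor of the block indexed by $(x_0,y)$. This block is $0\oplus q_\lambda$.
\end{proof}

The next argument is of the type used by Benoist \cite{Ben14} to study GIT stability of complete intersections.

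\begin{lemma}\label{lem:entry}
In adapted coordinates, for every $\alpha\in\bN^n$ there are indices $i,j$ such that $\alpha_i+\alpha_j\le2|\alpha|/n$ and the entry $(q_\lambda)_{ij}$ is a nonzero linear form in $\lambda$.
\end{lemma}

\begin{proof}
We may assume that $\alpha_1\le\dots\le\alpha_n$. By averaging, there are $l\le l'$ with $l+l'=n+1$ and $\alpha_l+\alpha_{l'}\le2|\alpha|/n$. Suppose that $(q_\lambda)_{ij}$ vanishes identically for all $i\le l$ and $j\le l'$. Let $L\subset L'\subset\bC^{n+k+1}$ be the coordinate subspaces with coordinates $x_0,y_1,\dots,y_l$ and $x_0,y_1,\dots,y_{l'}$. Then $Q_\lambda(L,L')=0$ for all $\lambda$. In particular, $\bP(L)\subset X$.

For $x\in L$, the functional $Q_\lambda(x,\cdot)$ lies in the annihilator of $L'$, which has dimension $n+k-l'=l+k-1$. Its coordinates are $l+k-1$ sections of the ample line bundle $\cO(1,1)$ on $\bP(L)\times\bP^{k-1}$. This variety has dimension $l+k-1$, so the sections have a common zero. This contradicts \eqref{eq:smooth}.
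\end{proof}

\section{Some results on filtrations}\label{sec:filtrations}

Let $V$ be a finite-dimensional vector space with a finite filtration $V=F^0V\supset F^1V\supset\dots\supset 0$. For $f\neq0$ in $V$, put $\wt f=\max\{s:f\in F^sV\}$. The \textbf{total weight} of $V$ is
\[
W(V)=\sum_{s\ge1}\dim F^sV .
\]
It is the sum of the weights of any basis compatible with the filtration. If a subspace $V'$ and the quotient $V/V'$ carry the induced filtrations, then $W(V)=W(V')+W(V/V')$. We bound total weights by determinants over the ring $\bC\{t\}$ of convergent power series.

\begin{lemma}\label{lem:det}
Let $M=\dim V$, and let $\Theta\colon V\to\bC\{t\}^M$ be a $\bC$-linear map such that $\Theta(F^sV)\subset t^s\bC\{t\}^M$ for all $s$. Then $W(V)\le\ord_t\det\Theta$. The determinant may be computed in any $\bC\{t\}$-basis of $V\otimes\bC\{t\}$.
\end{lemma}

\begin{proof}
A change of basis multiplies the determinant by a unit. In a compatible basis $f_1,\dots,f_M$, the $i$-th column is divisible by $t^{\wt f_i}$.
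\end{proof}

Next we recall the concave transform of \cite{BC11,WN14}, in the form that we need. Let $\Gamma\subset\bN^d$ be a monoid that generates the group $\bZ^d$, and let $\cC\subset\bR^d$ be the closed convex cone that it spans. Let $\varphi\colon\Gamma\to\bN$ be superadditive and bounded above by a linear form. The closed convex cone spanned by $\{(\gamma,s):\gamma\in\Gamma,\ 0\le s\le\varphi(\gamma)\}$ has the form $\{(x,s):x\in\cC,\ 0\le s\le\hat\varphi(x)\}$. The function $\hat\varphi$ is the \textbf{concave transform} of $\varphi$. It is superadditive and homogeneous of degree one.

\begin{lemma}\label{lem:transform}
If $\xi$ is an integral linear form that is positive on $\cC\setminus\{0\}$, then
\[
\lim_{m\to\infty}\frac{(d+1)\sum_{\xi(\gamma)\le m}\varphi(\gamma)}{m\cdot\#\{\gamma\in\Gamma:\xi(\gamma)\le m\}}
=\frac{\int_\cC\hat\varphi\,e^{-\xi}}{\int_\cC e^{-\xi}} .
\]
\end{lemma}

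\begin{proof}
We may assume that $\varphi\ne0$. Apply the counting theorem for graded semigroups \cite[Proposition 2.1]{LM09} to
\[
\{(\gamma,m):\xi(\gamma)\le m\}\qquad\text{and}\qquad\{(\gamma,s,m):\xi(\gamma)\le m,\ 0\le s\le\varphi(\gamma)\}.
\]
It shows that the limit is $d+1$ times the mean of $\hat\varphi$ on $\cC\cap(\xi\le1)$. By homogeneity, this equals the right side.
\end{proof}

We apply these notions to the second fundamental form.

\begin{setup}\label{setup}
Fix $p\in X$, adapted coordinates, and $\alpha\in\bN^n$. Let $F^s\bC[y]$ be the span of the monomials $y^\beta$ with $\alpha\cdot\beta\ge s$. Put
\[
U_m=\operatorname{span}\{y^bq^c:b\in\bN^n,\ c\in\bN^k,\ |b|+|c|\le m\},\qquad P_{a,j}=(I^j/I^{j+1})_{a+2j}.
\]
These spaces, and the graded pieces $R_a=P_{a,0}$ of $R$, carry the induced filtrations. By Lemma \ref{lem:normal}, the ring $P=\bigoplus P_{a,j}$ is the polynomial ring over $R$ in the classes of $q_1,\dots,q_k$. Its filtration is multiplicative.
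\end{setup}

The space $U_m$ is graded. Its part of degree $D$ is $(I^{D-m})_D$, where $I^j=\bC[y]$ for $j\le0$. Filtering by powers of $I$ gives
\begin{equation}\label{eq:additive}
W(U_m)=\sum_{a+j\le m}W(P_{a,j}),\qquad W(\bC[y]_{\le m})=\sum_{a+2j\le m}W(P_{a,j}).
\end{equation}
The same identities hold for dimensions. In particular, $\sum_m(\dim U_m)T^m=(1-T^2)^k/(1-T)^{n+k+1}$, and so
\begin{equation}\label{eq:dim}
\dim U_m=h^0(X,mH).
\end{equation}

A flag at a smooth point of $\Proj R$, together with the degree, defines a valuation $\nu$ on the homogeneous elements of $R$ with one-dimensional leaves \cite[Sections 1 and 2]{LM09}. Its value monoid $\Gamma$ generates $\bZ^{n-k}$. The degree is a linear form that is positive on the nonzero points of the associated cone $\cC$. For a nonzero element $\sum f_cq^c$ of $P_{a,j}$, define its value to be $(\nu(f_c),c)$, where $c$ is lexicographically minimal with $f_c\ne0$. This extension of $\nu$ again has one-dimensional leaves, and its value monoid is $\Gamma\times\bN^k$. Put
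\[
\varphi(\gamma,c)=\max\{\wt f: f\in P_{\deg\gamma,|c|},\ \nu(f)=(\gamma,c)\}.
\]
This function is superadditive and linearly bounded. Since $\dim F^sP_{a,j}$ is the number of values of $\nu$ on $F^sP_{a,j}\setminus\{0\}$, we have
\begin{equation}\label{eq:phi}
W(P_{a,j})=\sum_{\deg\gamma=a,\ |c|=j}\varphi(\gamma,c).
\end{equation}

Let $g(x,u)$ be the concave transform of $\varphi$ on $\cC\times\bR_{\ge0}^k$, and let $g_0(x)$ be that of $\varphi(\cdot,0)$ on $\cC$. Let $\mu$ be the probability measure on $\cC\times\bR^k_{\ge0}$ with density proportional to $e^{-\deg x-|u|}$, where $|u|=\sum u_j$. Note that $\int\deg x\,d\mu=n-k$ and $\int|u|\,d\mu=k$. Define
\[
\sigma(\alpha)=\int g(x,u)\,d\mu,\qquad\sigma_0(\alpha)=\int g_0(x)\,d\mu .
\]
Both are homogeneous of degree one in $\alpha$. By \eqref{eq:additive}, \eqref{eq:phi} and Lemma \ref{lem:transform} with $\xi=\deg x+|u|$,
\begin{equation}\label{eq:sigma}
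\sigma(\alpha)=\lim_{m\to\infty}\frac{(n+1)\,W(U_m)}{m\dim U_m}.
\end{equation}

\begin{proposition}\label{prop:concave}
In Setup \ref{setup}, we have $\sigma(\alpha)+\sigma_0(\alpha)\le2|\alpha|$.
\end{proposition}

\begin{proof}
The mean weight of the monomials of degree at most $m$ is $m|\alpha|/(n+1)$. Apply Lemma \ref{lem:transform} with $\xi=\deg x+2|u|$ to the second identity in \eqref{eq:additive}, and rescale $u$. This gives
\[
|\alpha|=\int g(x,u/2)\,d\mu .
\]
On the other hand, $2g(x,u/2)=g(2x,u)\ge g(x,u)+g(x,0)\ge g(x,u)+g_0(x)$. Integrating proves the claim.
\end{proof}

\section{K-stability and the second fundamental form}

\subsection{The stability threshold}
Let $E$ be a prime divisor over $X$, and let $A_X(E)$ be its log discrepancy. Filter $H^0(X,mH)$ by $\ord_E$, and put
\[
S(H;E)=\lim_{m\to\infty}\frac{W(H^0(X,mH))}{m\,h^0(X,mH)} .
\]
The only input we need from K-stability theory is the valuative criterion.

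\begin{theorem}[\cite{FO18,BJ20}]\label{thm:valuative}
The limit above exists, and
\[
\delta(X)=\inf_E\frac{A_X(E)}{\iota_X\,S(H;E)},
\]
where $E$ runs over the prime divisors over $X$. If $\delta(X)>1$, then $X$ is K-stable.
\end{theorem}

\subsection{A Wronskian estimate}
Take coordinates adapted to $p$ and set $x_0=1$. Then $H^0(X,mH)$ consists of the restrictions of the polynomials of degree at most $m$ in $y$ and $z$. Near $p$, the $y_i$ are local coordinates on $X$, and $z_j=-q_j(y)+O(|y|^3)$. So the lowest-order term of $y^bz^c$ is $\pm y^bq^c$. Choose a set $\cB_m$ of pairs $(b,c)$ with $|b|+|c|\le m$ such that the $y^bq^c$ form a basis of $U_m$. By \eqref{eq:dim}, the corresponding $y^bz^c$ form a basis of $H^0(X,mH)$.

\begin{lemma}\label{lem:point}
If $E$ is the exceptional divisor of the blow-up of a point $p\in X$, then $(n+1)S(H;E)=n+k$.
\end{lemma}

\begin{proof}
Take $\alpha=(1,\dots,1)$. The basis above has linearly independent lowest-order terms, so $W(H^0(X,mH))=W(U_m)$. For this $\alpha$ we have $g(x,u)=\deg x+2|u|$. Hence $\sigma(\alpha)=(n-k)+2k$.
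\end{proof}

For an arbitrary divisor, we let the point move along an arc transversal to it.

\begin{theorem}\label{thm:wronskian}
Let $E$ be a prime divisor over $X$. There are $p\in X$, coordinates adapted to $p$, and $\alpha\in\bN^n$ such that $|\alpha|=A_X(E)$ and $(n+1)S(H;E)\le\sigma(\alpha)$.
\end{theorem}

\begin{proof}
Let $\pi\colon\widetilde X\to X$ be a smooth birational model containing $E$. Choose local coordinates $u_1,\dots,u_n$ centered at a general point of $E$, with $E=(u_1=0)$. For small $t\in\bC$ and $\eta\in\bC^n$, put
\[
\phi(t,\eta)=\pi\big(t(1+\eta_1),\eta_2,\dots,\eta_n\big),\qquad p(t)=\phi(t,0),\qquad p=p(0).
\]
We work in an affine chart containing $p$. For $f\in H^0(X,mH)$, the power series $f\circ\phi$ is divisible by $t^{\ord_Ef}$.

Choose affine coordinates $(y,z)$ adapted to $p(t)$, with coefficients in $\bC\{t\}$. Write $q(y;t)$ for the second fundamental form at $p(t)$, and put $q(y)=q(y;0)$. The matrix $\partial(y\circ\phi)/\partial\eta$ at $\eta=0$ has entries in $\bC\{t\}$. Its determinant is a unit times $t$ times the Jacobian of $\pi$, so it has order $A_X(E)$. Put this matrix in Smith normal form, by linear changes of $y$ and $\eta$ over $\bC\{t\}$. These changes preserve the divisibility of $f\circ\phi$. We obtain $\alpha\in\bN^n$ with $|\alpha|=A_X(E)$ and
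\begin{equation}\label{eq:taylor}
y\circ\phi=t^\alpha\eta+O(|\eta|^2),\qquad z\circ\phi=-q(t^\alpha\eta;t)+O(|\eta|^3),
\end{equation}
where $t^\alpha\eta=(t^{\alpha_1}\eta_1,\dots,t^{\alpha_n}\eta_n)$. We use Setup \ref{setup} for this $\alpha$ and the coordinates at $t=0$.

Order the monomials in $y$ by weight, breaking ties arbitrarily. Choose a basis of $U_m$ whose elements have distinct least monomials, and let $\cM$ be the set of exponents of these monomials. Taking the coefficients of $y^\beta$ for $\beta\in\cM$ defines an isomorphism $U_m\to\bC^{\cM}$ that respects degrees. Moreover, $\sum_{\beta\in\cM}\alpha\cdot\beta=W(U_m)$. Define
\[
\Theta\colon H^0(X,mH)\to\bC\{t\}^{\cM},\qquad f\mapsto\big(\text{coefficient of $\eta^\beta$ in $f\circ\phi$}\big)_{\beta\in\cM}.
\]

The monomials $y^bz^c$ with $(b,c)\in\cB_m$ are a basis of $H^0(X,mH)\otimes\bC\{t\}$, because they are a basis at $t=0$. Group them by $|b|+2|c|$, and group $\cM$ by $|\beta|$. By \eqref{eq:taylor}, the matrix of $\Theta$ is block triangular with square diagonal blocks. The entries of these blocks are
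\[
\pm\, t^{\alpha\cdot\beta}\cdot\big(\text{coefficient of $y^\beta$ in $y^bq(y;t)^c$}\big).
\]
After removing the factors $t^{\alpha\cdot\beta}$, the blocks are invertible at $t=0$. Hence $\ord_t\det\Theta=W(U_m)$. Lemma \ref{lem:det} gives $W(H^0(X,mH))\le W(U_m)$, and we conclude by \eqref{eq:dim} and \eqref{eq:sigma}.
\end{proof}

\section{Degenerating the cone of lines}

We keep Setup \ref{setup}. Proposition \ref{prop:concave} bounds $\sigma+\sigma_0$, and in this section we bound $\sigma-\sigma_0$. Put $d=n-k$. For $f\in\bC[y]$, write $f^t(\eta)=f(t^\alpha\eta)$. This polynomial in $t$ and $\eta$ is divisible by $t^{\wt f}$.

Consider the extended Rees algebra
\[
\cR=\bigoplus_{s\in\bZ}t^{-s}F^sR\subset R[t,t^{-1}],
\]
where $F^sR=R$ for $s\le0$. It is a domain generated by $t$ and the elements $\eta_i=t^{-\alpha_i}y_i$. It defines a flat family of $d$-dimensional cones in $\bC^n$, whose fiber over $t\ne0$ is $(q^t=0)$. After a general unitary change of coordinates, write $\eta=(w,v)\in\bC^d\times\bC^k$, where $(w=0)$ meets the central fiber only at the origin. By the graded Nakayama lemma, there is $h\in\bC[t]$ with $h(0)\neq0$ such that $\cR[1/h]$ is finite over $\cA=\bC[t,1/h,w]$.

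This finite map is generically \'etale, so
\[
J=\det(\partial q^t/\partial v)
\]
is nonzero in $\cR$. The image of $(J=0)$ lies in a hypersurface $(tG=0)$ with $G(w,0)\not\equiv0$. Choose a ball $\bB\subset\bC^d$ and a disc $\bD$ around $t=0$ such that $hG$ has no zero on the closure of $\bB\times\bD$. Over $\bB\times(\bD\setminus\{0\})$, the family is then a finite unramified covering.

Replacing $\alpha$ by $e\alpha$, for a positive integer $e$, amounts to the base change $t\mapsto t^e$. The inequality we want is homogeneous in $\alpha$, so \emph{we assume from now on that the covering is trivial}. Its sheets are graphs $v=v_i(w,t)$. The functions $v_i$ are bounded, so they extend holomorphically to $\bB\times\bD$. Define
\[
\chi_i=\ord_tJ(w,v_i(w,t),t),\qquad\chi=\max_i\chi_i .
\]
After shrinking $\bB$ and $\bD$, we may assume that $J/t^{\chi_i}$ is bounded and nowhere zero on the $i$-th sheet, including at $t=0$. Let $\Omega$ be the set of arcs $\omega(t)=(w,v_i(w,t))$, for all $w\in\bB$ and all $i$.

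The next lemma selects arcs that play the role of Fekete points. Its first step is the classical comparison between a filtration and its integral closure.

\begin{lemma}\label{lem:fekete}
There is a constant $C$ with the following property. For every $a\in\bN$ and every basis $f_1,\dots,f_M$ of $R_a$, there are $\omega_1,\dots,\omega_M\in\Omega$ such that
\[
\ord_t\det\big(f_l^t(\omega_i)\big)\le W(R_a)+CM .
\]
\end{lemma}

\begin{proof}
Suppose that $f\in\cR[1/t]$ has no pole along any arc of $\Omega$. Then $f$ is holomorphic on every sheet. So the coefficients of its characteristic polynomial, which lie in $\cA[1/t]$, have no pole along $t=0$. Thus $f$ is integral over $\cA$. The elements of $\cR[1/(ht)]$ that are integral over $\cA$ form a finite $\cA$-module. Hence there is $C\in\bN$, independent of $f$, such that $t^Cf\in\cR[1/h]\cap\cR[1/t]=\cR$.

We may assume that the basis is compatible with the filtration. Then the elements $\tilde f_l=t^{-\wt f_l}f_l^t$ are a $\bC[t]$-basis of the part of $\cR$ of degree $a$. Let $L\subset\bC\{t\}^M$ be the submodule generated by the vectors $(\tilde f_l(\omega))_l$ for $\omega\in\Omega$. By the first paragraph, a vector of Laurent polynomials that pairs holomorphically with $L$ has poles of order at most $C$. By truncation, the same holds for vectors of Laurent series. By duality, $L\supset t^C\bC\{t\}^M$. By Nakayama's lemma, $M$ of the given generators form a basis of $L$. For the corresponding arcs, $\det(\tilde f_l(\omega_i))$ has order at most $CM$.
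\end{proof}

\begin{proposition}\label{prop:jacobian}
We have $\sigma(\alpha)-\sigma_0(\alpha)\le\chi$.
\end{proposition}

\begin{proof}
Fix $a$ and $j$, and take $f_l$ and $\omega_i$ as in Lemma \ref{lem:fekete}. Let $\zeta=(\zeta_1,\dots,\zeta_k)$ be variables, and let $\rho$ be the number of monomials of degree $j$ in $\zeta$. The elements $f_lq^c$ with $|c|=j$ are a basis of $P_{a,j}$, so $\dim P_{a,j}=M\rho$.

For $f\in(I^j)_{a+2j}$, the polynomial $f^t(\omega_i(t)+(0,\zeta))$ has no terms of degree less than $j$ in $\zeta$. Let $\Theta_i(f)$ be its part of degree $j$. It vanishes on $I^{j+1}$, and it is divisible by $t^s$ when $f\in F^s\bC[y]$. So Lemma \ref{lem:det} applies to
\[
\Theta=(\Theta_1,\dots,\Theta_M)\colon P_{a,j}\to\bC\{t\}^{M\rho}.
\]
We have $\Theta_i(f_lq^c)=f_l^t(\omega_i)\,(T_i\zeta)^c$, where $T_i$ is the matrix $\partial q^t/\partial v$ along $\omega_i$. The $j$-th symmetric power of $T_i$ has determinant $(\det T_i)^{j\rho/k}$. Therefore
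\[
\det\Theta=\pm\det\big(f^t_l(\omega_i)\big)^{\rho}\,\prod_{i=1}^M(\det T_i)^{j\rho/k}.
\]
Since $\ord_t\det T_i\le\chi$, we obtain $W(P_{a,j})\le\rho\,W(R_a)+M\rho\,(C+j\chi/k)$. By \eqref{eq:phi}, this reads
\[
\sum_{\deg\gamma=a,\ |c|=j}\varphi(\gamma,c)\ \le\sum_{\deg\gamma=a,\ |c|=j}\Big(\varphi(\gamma,0)+\frac{\chi}{k}|c|+C\Big).
\]
Sum over $a+j\le m$, and apply Lemma \ref{lem:transform} to the three functions $\varphi(\gamma,c)$, $\varphi(\gamma,0)$ and $|c|$ on $\Gamma\times\bN^k$. The constant $C$ disappears in the limit, and we get
\[
\sigma(\alpha)\le\sigma_0(\alpha)+\frac\chi k\int|u|\,d\mu=\sigma_0(\alpha)+\chi.\qedhere
\]
\end{proof}

\section{K-stability of smooth intersections of quadrics}

It remains to bound $\chi$. In this section, $|\cdot|$ applied to a complex vector is the Euclidean norm, and integrals over complex vector spaces are taken with respect to Lebesgue measure. The letters $c$ and $C$ denote positive constants that do not depend on $t$.

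\begin{lemma}\label{lem:gaussian}
For all small $t\ne0$,
\[
|t|^{-2\chi}\le C\int_{\bC^k}\frac{d\lambda}{\|q_\lambda^t\|},
\]
where $q^t_\lambda$ is the matrix with entries $t^{\alpha_i+\alpha_j}(q_\lambda)_{ij}$.
\end{lemma}

\begin{proof}
For $\epsilon>0$, put
\[
Z_\epsilon=\int_{\bC^n}e^{-|\eta|^2}\,(\pi\epsilon)^{-k}e^{-|q^t(\eta)|^2/\epsilon}\,d\eta .
\]
Fix $t\ne0$ and a sheet with $\chi_i=\chi$. Near this sheet, $w$ and $u=q^t(\eta)$ are holomorphic coordinates, and $d\eta=|J|^{-2}dw\,du$. The functions $(\pi\epsilon)^{-k}e^{-|u|^2/\epsilon}$ form an approximate identity on $\bC^k$. Hence
\[
\liminf_{\epsilon\to0}Z_\epsilon\ge\int_{\bB}e^{-|w|^2-|v_i|^2}|J|^{-2}\,dw\ge c\,|t|^{-2\chi}.
\]

For an upper bound, use the Fourier representation
\[
(\pi\epsilon)^{-k}e^{-|u|^2/\epsilon}=\pi^{-2k}\int_{\bC^k}e^{-\epsilon|\lambda|^2+2\sqrt{-1}\operatorname{Re}(\lambda\cdot u)}\,d\lambda .
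\]
In suitable unitary coordinates, the form $q^t_\lambda$ is $\sum s_l\eta_l^2$, where the $s_l\ge0$ are its singular values. Separating real and imaginary parts gives
\[
\int_{\bC^n}e^{-|\eta|^2+2\sqrt{-1}\operatorname{Re}q^t_\lambda(\eta)}\,d\eta=\pi^n\prod_l(1+4s_l^2)^{-1/2}\le\frac{\pi^n}{\|q^t_\lambda\|}.
\]
The last inequality holds because a minor of size $r$ is at most the product of the $r$ largest singular values. By Fubini's theorem, $Z_\epsilon\le\pi^{n-2k}\int\|q_\lambda^t\|^{-1}d\lambda$ for every $\epsilon$.
\end{proof}

\begin{proposition}\label{prop:chi}
We have $\displaystyle\chi\le\frac{2kn-3k+1}{n(n-k)}\,|\alpha|$.
\end{proposition}

\begin{proof}
Let $0<|t|\le1$, and write $\lambda=r\lambda'$ with $r\geq1$ and $|\lambda'|=1$. A minor of $q^t_\lambda$ is the corresponding minor of $q_\lambda$ times a power of $t$ with exponent at most $2|\alpha|$. Since $\deg\Delta-2k=\iota_X$, Lemma \ref{lem:minors} gives
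\[
\|q^t_\lambda\|\ge c\,|t|^{2|\alpha|}\,r^{\iota_X}|\Delta(\lambda')| .
\]
By Lemma \ref{lem:entry}, there is also a nonzero linear form $\ell$ such that
\[
\|q^t_\lambda\|\ge|t|^{2|\alpha|/n}\,r\,|\ell(\lambda')| .
\]
We take a weighted geometric mean of these two bounds. Put
\[
\theta_0=\frac{\iota_X-2k}{\iota_X-1}=\frac{n+1-3k}{n-k}\in(0,1).
\]
For $0<\theta<\theta_0$, put
\[
b=(1-\theta)\iota_X+\theta,\qquad e=\Big(1-\theta+\frac\theta n\Big)|\alpha|,\qquad\psi=|\Delta|^{1-\theta}|\ell|^{\theta}.
\]
Then $b>2k$, and $\|q^t_\lambda\|\ge c\,\max\{1,|t|^{2e}r^b\psi(\lambda')\}$.

For $K>0$, the integral $\int_0^\infty\min\{1,(Kr^b)^{-1}\}\,r^{2k-1}dr$ converges and is a constant multiple of $K^{-2k/b}$. The region $|\lambda|\le1$ contributes a bounded amount to the integral in Lemma \ref{lem:gaussian}. Therefore
\[
|t|^{-2\chi}\le C+C\,|t|^{-4ke/b}\int_{|\lambda'|=1}\psi(\lambda')^{-2k/b}\,d\lambda' .
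\]
Since $2k/b<1$, the integrand is at most $1+|\Delta|^{-1}+|\ell|^{-1}$. By Lemma \ref{lem:lc}, the function $|\Delta|^{-2s}$ is locally integrable on $\bC^k\setminus\{0\}$ for every $s<1$. The same is true of $|\ell|^{-2s}$. Taking $s=\frac12$ and using homogeneity, we see that the integral over the sphere is finite.

Letting $t\to0$ gives $\chi\le2ke/b$. As $\theta\to\theta_0$ we have $b\to2k$, and so
\[
\chi\le\Big(1-\frac{n-1}{n}\,\theta_0\Big)|\alpha|=\frac{2kn-3k+1}{n(n-k)}\,|\alpha| .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:sigma}
For every $p\in X$, all coordinates adapted to $p$, and every $\alpha\in\bN^n$,
\[
\sigma(\alpha)\le\frac{2n^2-3k+1}{2n(n-k)}\,|\alpha| .
\]
\end{theorem}

\begin{proof}
Both sides are homogeneous, so we may replace $\alpha$ by a multiple for which $\chi$ is defined. Adding Propositions \ref{prop:concave} and \ref{prop:jacobian} gives $\sigma(\alpha)\le|\alpha|+\chi/2$. Now apply Proposition \ref{prop:chi}.
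\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:delta}]
By Theorems \ref{thm:wronskian} and \ref{thm:sigma}, every prime divisor $E$ over $X$ satisfies
\[
(n+1)\,S(H;E)\le\frac{2n^2-3k+1}{2n(n-k)}\,A_X(E).
\]
By Theorem \ref{thm:valuative},
\[
\delta(X)\ge\frac{2n(n+1)(n-k)}{(n+1-k)(2n^2-3k+1)}=1+\frac{(k-1)(n+1-3k)}{(n+1-k)(2n^2-3k+1)} .
\]
This exceeds $1$ because $k\ge2$ and $n\ge3k$. Hence $X$ is K-stable. Finally, the blow-up of a point has log discrepancy $n$, so Lemma \ref{lem:point} gives
\[
\delta(X)\le\frac{n(n+1)}{(n+1-k)(n+k)}=1+\frac{k(k-1)}{(n+1-k)(n+k)} .\qedhere
\]
\end{proof}

\end{document}
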